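\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand*{\dif}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Defocusing Manakov hydrodynamics]{\bf The semiclassical limit and the Riemann problem of the defocusing Manakov hydrodynamics}
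\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Manakov system is the basic integrable model of a dispersive fluid with several components. Its behavior after wave breaking has not been established, even for step-like data. We determine the semiclassical limit of the defocusing system for all times and any number of components. The data are single-phase WKB waves of arbitrary shape whose polarization never jumps to an orthogonal direction. The total density and momentum have the same limits as for the scalar equation, and are read off from a $g$-function fixed by sign conditions. The polarization converges strongly and is frozen in the mass coordinate. Thus the components do not pass through one another, even inside a dispersive shock or in a collision at high speed. For the Riemann problem between two polarized plane waves, orthogonal polarizations included, we obtain the six scalar wave patterns together with one contact discontinuity, and identify the local waves up to phase shifts.
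\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Manakov system \cite{Man} is the integrable vector form of the nonlinear Schr\"odinger (NLS) equation. It governs the two polarizations of light in a randomly birefringent fiber, and mixtures of Bose--Einstein condensates with equal scattering lengths \cite{Ham}.

We study the defocusing system
\begin{equation}\label{eq}
\ii\e\q_t+\frac{\e^2}{2}\q_{xx}-|\q|^2\q=0,\qquad x\in\R,\quad t\ge0,
\end{equation}
for a row vector $\q\in\C^N$, $N\ge2$. The first question is the limit $\e\to0$ for single-phase WKB data
\begin{equation}\label{wkb}
\q(x,0)\simeq A_0(x)\,\n_0(x)\,e^{\ii S_0(x)/\e},\qquad |\n_0|=1,
\end{equation}
where $\n_0$ is called the polarization. The second is the Riemann problem. There $\e=1$, $t\to\infty$, and the datum $\q_0\in H^1_\loc(\R)$ joins two polarized plane waves:
\begin{equation}\label{step}
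\q_0-A_l\n_le^{-2\ii\mu_lx}\in H^1(-\infty,0),\qquad \q_0-A_r\n_re^{-2\ii\mu_rx}\in H^1(0,\infty),\qquad |\n_l|=|\n_r|=1.
\end{equation}

The hydrodynamic variables are the $N\times N$ matrices $\mathsf S=\q^*\q$ and $\mathsf J=\frac{\e}{2\ii}(\q^*\q_x-\q_x^*\q)$. Their traces are the density $\rho$ and the momentum $J$. They obey
\begin{equation}\label{cons}
\mathsf S_t+\mathsf J_x=0,\qquad \rho_t+J_x=0,\qquad J_t+F_x=0,\qquad F=\e^2|\q_x|^2+\frac{\rho^2}{2}-\frac{\e^2}{4}\rho_{xx}.
\end{equation}
The \emph{mass coordinate} $m^\e$ is defined by $\dif m^\e=\rho\dif x-J\dif t$ and $m^\e(0,0)=0$. While the flow is smooth, the formal limit is the Euler system with pressure $\rho^2/2$, and the polarization is carried by the fluid. It is not clear that either statement has a counterpart after breaking. The energy does not favor separated components, two beams of the linear equation would simply cross, and a relative velocity between components triggers an instability \cite{FMMW}.

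For the scalar equation, Grenier \cite{Gr} justified the Euler system before breaking. Jin, Levermore and McLaughlin \cite{JLM} found the weak limit at all times for reflectionless approximations of single-well data, extending the theory of Lax and Levermore \cite{LL}. El et al.\ \cite{El} classified the Riemann problem by Whitham theory. Jenkins \cite{Jen} proved one of the six cases, and Wang and Yan \cite{WY} treated all of them with the $g$-function mechanism of \cite{DVZ}.

Much less is known for \eqref{eq}. Limits of coupled NLS systems have been proved in the smooth regime \cite{LZ}. Inverse scattering on a nonzero background was developed by Prinari, Ablowitz and Biondini \cite{PAB}, and for non-parallel polarizations by Abeya, Biondini and Prinari \cite{ABP}. Long-time asymptotics on a background of constant density are recent; see \cite{ZGLL} and its references. Adriazola and Biondini \cite{AB} put the dispersionless system in Riemann invariant form and proposed the study of its Riemann problems. We know of no rigorous result for \eqref{eq} that covers a dispersive shock wave (DSW) with nonconstant polarization.

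Our starting point is the idea behind \cite{WY}. On each ray the wave is determined by a $g$-function whose bands are cut from those of the two backgrounds, and the correct $g$-function is recognized by its table of signs. We extend this table to arbitrary profiles and prove that it determines $g$. The Lax pair of \eqref{eq} has $N-1$ further solutions, which could destroy the table. We control them by a conserved transmission matrix $\tau(z)$, and the same matrix freezes the polarization.

Several tools are borrowed. The solutions that define $\tau$ are versions of the auxiliary eigenfunctions of \cite{PAB,ABP}. The sign conditions are inequalities of Lax--Levermore type. Encoding the data by a monotone relation between two height functions parallels H\"ubner and Doyon \cite{HD}, and the splicing of two spectra at a moving point goes back to Bikbaev \cite{Bik}. We also use subharmonicity of transfer matrix norms as in \cite{CS}, an interaction Morawetz identity \cite{PV}, and Kotani theory \cite{Kot,JM,DJ}.

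\subsection{The $g$-function and the modulated solutions}\label{secg}

For $j\in\{l,r\}$ put $\lambda_j^\pm=\mu_j\pm A_j$ and $\cI_j=(\lambda_j^-,\lambda_j^+)$. Let $\cR(z;a,b)=\sqrt{(z-a)(z-b)}$, cut along $[a,b]$, with $\cR\sim z$ at infinity. For $s\in\R$ set
\[
B^-=\overline{\cI_l\cap(-\infty,s)},\qquad B^+=\overline{\cI_r\cap(s,\infty)},\qquad B=B^-\cup B^+ .
\]
A nonempty $B^\pm=[a_\pm,b_\pm]$ is called a band. Define
\begin{equation}\label{g}
g(z)=2\int_s^z(\zeta-s)\prod_{\rm bands}\frac{\zeta-\nu_\pm}{\cR(\zeta;a_\pm,b_\pm)}\dif\zeta,\qquad \im z>0,
\end{equation}
where the $\nu_\pm$ are chosen so that $\dif g$ has zero integral over each band. At infinity,
\begin{equation}\label{ginf}
g(z)=z^2+\xi z+g_\infty-\frac{\bar m}{2z}+\mathcal O(z^{-2}),\qquad \xi=-2s+\sum_{\rm bands}(a_\pm+b_\pm-2\nu_\pm),
\end{equation}
with real coefficients. Lemma \ref{lemg} shows that $s\mapsto\xi$ is a decreasing homeomorphism of $\R$. We therefore regard $s$, $B$, $g$ and $\bar m$ as functions of $\xi$. Formula \eqref{g} collects the $g$-functions that are built region by region in \cite{WY}.

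To $B(\xi)$ we attach a set $\cW(\xi)$ of scalar waves $q(y)$. If $B=\varnothing$, it contains only $q=0$. If $B=[\mu-A,\mu+A]$, it consists of the plane waves $Ae^{-2\ii\mu y+\ii\vartheta}$. If $B=[\lambda_4,\lambda_3]\cup[\lambda_2,\lambda_1]$ with $\lambda_3<\lambda_2$, it consists of all translates and phase rotations of the elliptic wave
\begin{equation}\label{ell}
|q|^2=c_3^2+(c_2^2-c_3^2)\,\mathrm{sn}^2\big(\sqrt{c_1^2-c_3^2}\,y\big),\qquad \partial_y\arg q=-\frac12\sum_{i=1}^4\lambda_i-\frac{c_1c_2c_3}{|q|^2}.
\end{equation}
Here $2c_1=\lambda_1+\lambda_2-\lambda_3-\lambda_4$, $2c_2=\lambda_1-\lambda_2+\lambda_3-\lambda_4$, $2c_3=\lambda_1-\lambda_2-\lambda_3+\lambda_4$, and the squared modulus is $(c_2^2-c_3^2)/(c_1^2-c_3^2)$. When $c_3=0$, the wave changes sign at its zeros.

We use one classical fact about these waves \cite{DJ,GH,BLY}, and only for Theorem \ref{thm3}(ii). The set $\cW(\xi)$ consists exactly of the continuous potentials whose Zakharov--Shabat operator has no spectrum in the interior of $B(\xi)$ and is reflectionless almost everywhere outside $B(\xi)$.

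\subsection{The classification of the wave patterns}\label{secclass}

As $\xi$ increases, $s$ moves from right to left through the four points $\lambda^\pm_{l,r}$. Between the left and the right plane wave, the definition of $B$ produces the patterns of \cite{El,WY}:
\begin{center}
\begin{tabular}{lll}
Case A & $\lambda_r^+>\lambda_r^->\lambda_l^+>\lambda_l^-$ & DSW, unmodulated elliptic wave, DSW\\
Case B & $\lambda_l^+>\lambda_l^->\lambda_r^+>\lambda_r^-$ & rarefaction, vacuum, rarefaction\\
Case C & $\lambda_r^+>\lambda_l^+>\lambda_r^->\lambda_l^-$ & DSW, plane wave, DSW\\
Case D & $\lambda_l^+>\lambda_r^+>\lambda_l^->\lambda_r^-$ & rarefaction, plane wave, rarefaction\\
Case E & $\lambda_r^+>\lambda_l^+>\lambda_l^->\lambda_r^-$ & DSW, plane wave, rarefaction\\
Case F & $\lambda_l^+>\lambda_r^+>\lambda_r^->\lambda_l^-$ & rarefaction, plane wave, DSW
\end{tabular}
\end{center}
Our proofs treat these cases together and also allow equalities among the $\lambda^\pm_{l,r}$.

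\subsection{Notation}

We write $\C^+$ for the upper half-plane, $Y=\im z$ and $\theta=xz+tz^2$. A star denotes the conjugate transpose, and $\Pi_j=I-\n_j^*\n_j$. Constants $C$ are independent of $\e\in(0,1]$ and are locally uniform in $(x,t)$.

A \emph{test function} is a bounded nonnegative $\phi\in H^1(\C^+)$ with bounded support. If $v$ is harmonic in $\C^+$ and belongs to $H^1$ of every half-disc, we put
\[
\langle\partial_Yv,\phi\rangle=-\int_{\C^+}\nabla v\cdot\nabla\phi .
\]
This depends only on the trace of $\phi$ on $\R$. It equals $\int_\R\phi\,\partial_Yv$ when $\nabla v$ is continuous up to $\R$ apart from finitely many inverse square root singularities. Values on $\R$ are always traces, defined almost everywhere.

\section{The main theorems}

The precise form of \eqref{wkb} is the following.
\begin{enumerate}[label=(H\arabic*)]
\item The real functions $A_0\ge0$ and $\mu_0$ are bounded and measurable. They equal $A_l,\mu_l$ for $x\le-R$ and $A_r,\mu_r$ for $x\ge R$, where $A_l,A_r\ge0$. We put $S_0=-2\int_0^x\mu_0$ and $m_0=\int_0^xA_0^2$.
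\item The unit vector $\n(m)$ equals $\n_l$ for $m\le m_0(-R)$ and $\n_r$ for $m\ge m_0(R)$. It is Lipschitz except for finitely many jumps, which lie strictly between these two values. We put $\ba_0=A_0\,\n(m_0)$.
\item The data are $\q^\e(x,0)=\ba^\e(x)e^{\ii S_0(x)/\e}$, where
\[
\|\ba^\e-\ba_0\|_{L^2(\R)}\to0,\qquad \|\ba^\e-\ba_0\|_{L^4(\R)}+\|\e\ba^\e_x\|_{L^2(\R)}\le C.
\]
\item At every jump of $\n$ one has $\n(m+0)\,\n(m-0)^*\ne0$.
\end{enumerate}
The solutions $\q^\e$ are global (Appendix \ref{appA}). The limit depends on $A_0$ and $\mu_0$ through the harmonic functions
\begin{equation}\label{uy}
u_y(z)=\int_0^y\im\cR\big(z;\mu_0(x)-A_0(x),\mu_0(x)+A_0(x)\big)\dif x,\qquad y\in\R.
\end{equation}
These are continuous up to $\R$, belong to $H^1$ of every half-disc, and are nondecreasing in $y$.

A function $u$ on $\C^+$, which plays the role of $\im g$, is called \emph{admissible at $(x,t)$} if it has two properties.
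\begin{enumerate}[label=(G\arabic*)]
\item It is harmonic and belongs to $H^1$ of every half-disc. Moreover $|u-\im\theta|\le C(1+|z|)$, and $u(\ii Y)-xY\to0$ as $Y\to\infty$.
\item For all $y\in\R$, $\delta>0$ and both signs, $\pm\langle\partial_Y(u-u_y),\phi\rangle\ge0$ for every test function whose trace vanishes outside $\{\pm(u-u_y)>\delta\}$.
\end{enumerate}
Condition (G2) is the weak form of the sign rule $(u-u_y)\,\partial_Y(u-u_y)\ge0$ on $\R$.

\begin{theorem}[Density and momentum]\label{thm1}
Assume {\rm(H1)--(H4)}. For every $x\in\R$ and $t\ge0$ there is exactly one admissible function $u(\cdot\,;x,t)$. As $\e\to0$,
\begin{equation}\label{mlim}
m^\e(x,t)\longrightarrow m(x,t):=\lim_{Y\to\infty}2Y\big(u(\ii Y;x,t)-xY\big)
\end{equation}
locally uniformly. Consequently $\rho^\e(\cdot,t)\rightharpoonup m_x(\cdot,t)$ in $L^2_\loc(\R)$ for every $t$, and $J^\e\rightharpoonup-m_t$ in $L^{4/3}_\loc(\R\times[0,\infty))$. These limits do not depend on $N$ or on $\n$.
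\end{theorem}

\begin{theorem}[Polarization]\label{thm2}
Assume {\rm(H1)--(H4)} and put $\mathsf P(m)=\n(m)^*\n(m)$. For every $t\ge0$,
\[
\q^\e(\cdot,t)-\q^\e(\cdot,t)\,\mathsf P\big(m(\cdot,t)\big)\longrightarrow0\qquad\text{strongly in }L^2_\loc(\R).
\]
In particular $\mathsf S^\e(\cdot,t)\rightharpoonup m_x\,\mathsf P(m)$, which gives the limiting density of each component.
\end{theorem}

\begin{theorem}[Riemann problem]\label{thm3}
Let $\e=1$ and let $\q_0$ satisfy \eqref{step} with $A_l,A_r>0$. If $\n_l\n_r^*=0$, assume also that $\q_0$ equals the two plane waves for large $|x|$. Let $\xi_c$ be a zero of the nondecreasing function $\bar m$ in \eqref{ginf}. Put $\n_\xi=\n_l$ for $\xi<\xi_c$ and $\n_\xi=\n_r$ for $\xi\ge\xi_c$. Then the following hold as $t\to\infty$.

{\rm(i)} For all $\xi_1<\xi_2$,
\[
\frac1t\int_{\xi_1t}^{\xi_2t}\q^*\q\dif x\longrightarrow\int_{\xi_1}^{\xi_2}\n_\xi^*\n_\xi\dif\bar m(\xi).
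\]

{\rm(ii)} For every $K>0$,
\[
\inf_{q\in\cW(\xi)}\ \sup_{|y|\le K}\big|\q(\xi t+y,t)-q(y)\,\n_\xi\big|\longrightarrow0\qquad\text{in measure on }|\xi|\le K.
\]
Both statements also hold for the dam-break problem $A_r=0$, with $\n_r=\n_l$.
\end{theorem}

\begin{remark}
The ray $x=\xi_ct$ is a contact discontinuity. Put $\mu_*=(\lambda_l^-+\lambda_r^+)/2$. If $\mu_*\in\cI_l\cap\cI_r$, then $\xi_c=-2\mu_*$ is the velocity of the middle plane wave. In Case B the vacuum separates the two polarizations. For stronger shocks the contact lies in the oscillatory zone.

As an example take a head-on collision of two different species, with $A_l=A_r=A$, $\mu_r=-\mu_l=\mu>0$, $\n_l=(1,0)$ and $\n_r=(0,1)$. By symmetry $\xi_c=0$. Hence $\int_0^{Kt}|q_1|^2\dif x=o(t)$ for every $K$, however large $\mu$ is and however small $A$ is. For the linear equation this integral grows like $2\mu A^2t$ when $K>2\mu$.
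\end{remark}

\begin{remark}
The theorems give no phase shifts or convergence rates, and they do not detect finitely many solitons. The ideal discontinuous step has infinite energy and is not covered, but every $H^1$ smoothing of it on a bounded interval is. We do not treat data in which several components already overlap with different velocities.
\end{remark}

\section{The proofs of the main theorems}

By Appendix \ref{appA} we may assume that each datum is smooth and equals the left or right plane wave for $|x|\ge R_\e$. We often drop the superscript $\e$. System \eqref{eq} is the compatibility condition of
\begin{equation}\label{lax}
\e\Psi_x=(-\ii z\sigma+Q)\Psi,\qquad \e\Psi_t=\Big(-\ii z^2\sigma+zQ-\frac{\ii}{2}(Q^2+\e Q_x)\sigma\Big)\Psi,\qquad Q=\begin{pmatrix}0&\q\\ \q^*&0\end{pmatrix},
\end{equation}
where $\sigma=\mathrm{diag}(1,-I_N)$. Write a column as $\Psi=(\Psi_0,\hat\Psi)\in\C\times\C^N$ and put $[\Psi]=|\hat\Psi|^2-|\Psi_0|^2$. The shifted solution $h=e^{-\ii\theta/\e}\Psi$ satisfies
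\begin{gather}
\e\partial_xh_0=-2\ii zh_0+\q\hat h,\qquad \e\partial_x\hat h=\q^*h_0,\label{hx}\\
\e\partial_x[\Psi]=-2Y|\Psi|^2,\qquad \e\partial_x[h]=-4Y|h_0|^2.\label{mono}
\end{gather}

Let $z\in\C^+$, and put $\cR_j=\cR(z;\lambda_j^-,\lambda_j^+)$ and $\gamma_j=\im\cR_j\ge Y$. Where $\q=A_j\be(x)$ is the $j$-th plane wave, \eqref{hx} has the constant solutions $(0,w)$ with $w\in\Ran\Pi_j$. It has two further solutions, parallel to
\begin{equation}\label{pw}
(1,k_j\be^*)\quad\text{and}\quad(-k_j,\be^*),\qquad k_j=\frac{\ii A_j}{z-\mu_j+\cR_j}.
\end{equation}
Their lengths are proportional to $e^{(Y+\gamma_j)x/\e}$ and $e^{(Y-\gamma_j)x/\e}$ respectively. For fixed $\e$ the $t$-equation has bounded coefficients, so boundedness and decay as $x\to\pm\infty$ do not depend on $t$.

Hence, up to a factor, exactly one solution $\psi$ of \eqref{lax} decays as $x\to-\infty$. By \eqref{mono} we have $[\psi]<0$. Normalize it by $\psi_0(0,0)=1$ and put
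\begin{equation}\label{ue}
u^\e(z;x,t)=\e\log|\psi_0(x,t)|,\qquad \rr=\hat\psi/\psi_0 .
\end{equation}
Then $u^\e$ is harmonic in $\C^+$ and $|\rr|<1$.

The argument has four steps. First, we construct the transmission matrix $\tau$ and show that its determinant is not exponentially small. Second, we deduce that $u^\e$ converges to the unique admissible function. Third, we show that the flux of polarization relative to the fluid tends to zero. Finally, for step-like data we verify that $\im g$ is admissible.

\subsection{The conserved transmission matrix}

Let $\cS$ be the $N$-dimensional space of shifted solutions that are bounded as $x\to+\infty$. For $h\in\cS$ the solution $\Psi=e^{\ii\theta/\e}h$ decays there, so $[\Psi]=\frac{2Y}{\e}\int_x^\infty|\Psi|^2$. Restrict this integral to $(x,x+\e)$, where $\e^{-1}\int|\q|\le C\e^{-1/4}$ by Lemma \ref{lemA1}. Gronwall's inequality gives
\begin{equation}\label{pos}
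2Y\exp\big(-2|z|-C\e^{-1/4}\big)\,|h|^2\le[h]\le|h|^2,\qquad h\in\cS.
\end{equation}
In particular $e^{-\ii\theta/\e}\psi\notin\cS$.

For $w\in\Ran\Pi_l$, take the shifted solution that equals $(0,w)$ for $t=0$ and $x\le-R_\e$. Subtract the unique multiple of $e^{-\ii\theta/\e}\psi$ that brings it into $\cS$, and call the result $h_w$. For $h\in\cS$ put $\pi h=\lim_{x\to+\infty}\Pi_r\hat h(x,0)$. The kernel of $\pi$ is spanned by one solution $f$. We define
\[
\tau(z):\Ran\Pi_l\to\Ran\Pi_r,\quad \tau w=\pi h_w,\qquad U^\e(z)=-\e\log|\det\tau(z)|.
\]
The determinant is taken in orthonormal bases. The map $\tau$ is analytic in $\C^+$ and depends only on the initial datum.

\begin{lemma}\label{lemtau}
At every point $(x,t)$, for all $w\in\Ran\Pi_l$ and $c\in\C$,
\begin{equation}\label{star}
[h_w]\le|w|^2,\qquad [h_w+cf]\ge|\tau w|^2\ge|\det\tau|^2|w|^2 .
\end{equation}
Hence $U^\e\ge0$. If $\det\tau(z)\neq0$, the function $\beta=\max_{w\ne0}|h_{w,0}|^2/[h_w]$ satisfies
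\begin{equation}\label{beta}
\int_\R\beta(x,t)\dif x\le\frac{U^\e(z)}{2Y}\qquad\text{for all }t.
\end{equation}
\end{lemma}

\begin{proof}
The $t$-equation gives $\e\partial_t\hat h=(z\q^*-\frac{\ii\e}{2}\q_x^*)h_0+\frac{\ii}{2}\q^*\q\hat h$. As $x\to+\infty$, both $\Pi_r\q^*$ and $\Pi_r\q_x^*$ tend to zero, locally uniformly in $t$. Therefore $\Pi_r\hat h(x,t)\to\pi h$ for all $t$ and all $h\in\cS$. Since $[h]\ge0$, \eqref{mono} shows that $h_0$ is square integrable at $+\infty$. As $[h]$ is nonincreasing in $x$, it follows that $[h]\ge|\pi h|^2$ everywhere.

As $x\to-\infty$, the generator of the shifted $t$-equation, applied to $(0,w)$, tends to zero. By Gronwall's inequality, $h_w(x,t)\to(0,w)$ for all $t$. Hence $[h_w]\le|w|^2$. So $\tau$ is a contraction, and its least singular value is at least $|\det\tau|$. This proves \eqref{star}.

Let $D(x,t)$ be the determinant of the Hermitian form $w\mapsto[h_w]$. By \eqref{mono}, $\e\partial_x\log D=-4Y\beta$. Since $|\det\tau|^2\le D\le1$, integration gives \eqref{beta}.
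\end{proof}

\begin{lemma}\label{lemU}
Under {\rm(H1)--(H4)}, $U^\e\to0$ in $L^1_\loc(\C^+)$.
\end{lemma}

\begin{proof}
We first compute $\tau$ at $z=\ii Y$ with $2Y=1/(\e\zeta)$, where $\zeta>0$ is fixed. Take $t=0$, $|w|=1$ and $h=h_w$, and write $h_0=\e e^{\ii S_0/\e}\eta$. By \eqref{hx}, \eqref{mono} and \eqref{star},
\[
\|\eta\|_{L^2(\R)}^2\le\frac\zeta2,\qquad |\hat h|^2\le1+\e^2|\eta|^2,\qquad \hat h_x=(\ba^\e)^*\eta,\qquad \e^2\eta_x-2\ii\e\mu_0\eta=\frac\eta\zeta+\ba^\e\hat h .
\]
Thus $\hat h$ is bounded in $W^{1,4/3}_\loc$. Along a subsequence, $\eta$ converges weakly in $L^2$ and $\hat h$ converges locally uniformly. The limit satisfies $|\hat h|\le1$ and $\hat h_x=-\zeta\ba_0^*\ba_0\hat h$.

The variation of $\Pi_l\hat h$ on $x\le-R$ and that of $\Pi_r\hat h$ on $x\ge R$ are at most $\|\ba^\e-\ba_0\|_{L^2}\|\eta\|_{L^2}$, which tends to zero. In the limit, therefore, $\Pi_l\hat h(-R)=w$, and then $\hat h(-R)=w$ because $|\hat h|\le1$. Passing to the mass coordinate, we conclude that $\tau(\ii Y)w\to\Pi_rH(m_0(R))$, where
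\[
H'(m)=-\zeta\,\n^*\n\,H,\qquad H(m_0(-R))=w.
\]

Next comes an adiabatic estimate for large $\zeta$. Put $\alpha=\n H$. On an interval of continuity of $\n$ with left end $m_k$,
\[
\alpha'=-\zeta\alpha+\n'H,\qquad \big(|H|^2-|\alpha|^2\big)'=-2\re(\bar\alpha\,\n'H).
\]
So $|\alpha|\le e^{-\zeta(m-m_k)}+C/\zeta$, and $|H|^2-|\alpha|^2$ changes by $\mathcal O(1/\zeta)$ across the interval. Just before a jump we have $\alpha=\mathcal O(1/\zeta)$. Up to an error of that order, the jump multiplies $|H|^2-|\alpha|^2$ by at least $|\n(m+0)\n(m-0)^*|^2$. By (H4) there is $\kappa>0$ such that $|\Pi_rH(m_0(R))|\ge\kappa$ for all unit $w$ and all large $\zeta$. Hence
\begin{equation}\label{far}
\limsup_{\e\to0}\,Y\,U^\e(\ii Y)\le\frac{(N-1)\log(1/\kappa)}{2\zeta}.
\end{equation}

It remains to move this bound to a compact set $K\subset\C^+$. Since $|\det\tau|\le1$, the function $U^\e$ is the sum of a nonnegative harmonic function and of terms $\e\log|(z-\bar z_k)/(z-z_k)|$, one for each zero $z_k$. Each summand $V$ satisfies
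\[
\int_KV\le C_KY\,V(\ii Y)\qquad\text{for }Y\ge1.
\]
For the harmonic part this is Harnack's inequality. For a zero, the integral of the logarithm over $K$ is at most $C_K\im z_k/|z_k+\ii|^2$, while its value at $\ii Y$ is at least
\[
\frac{2Y\im z_k}{|z_k+\ii Y|^2}\ge\frac{2\im z_k}{Y|z_k+\ii|^2}.
\]
By \eqref{far}, $\limsup_{\e\to0}\int_KU^\e\le C/\zeta$. Now let $\zeta\to\infty$.
\end{proof}

Hypothesis (H4) is not used again. We need only the following consequence of Lemma \ref{lemU}:
\begin{equation}\label{T}
\text{every sequence }\e\to0\text{ has a subsequence along which }U^\e\to0\text{ almost everywhere in }\C^+ .
\end{equation}
The limits below do not depend on the subsequence, so we work along such a subsequence.

\subsection{Convergence to the $g$-function}

Fix $(x,t)$ and $y$. Let $T(z)$ be the matrix that maps $\Psi(y,0)$ to $\Psi(x,t)$ for solutions of \eqref{lax}. It is entire in $z$ and satisfies $T(\bar z)^*\sigma T(z)=\sigma$. Hence $\|T(\bar z)\|=\|T(z)^{-1}\|$. Put
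\[
v^\e(z)=u^\e(z;x,t)-u^\e(z;y,0),\qquad d(z)=\im\big((x-y)z+tz^2\big).
\]

\begin{lemma}\label{lemT}
If $z\in\C^+$ and $U^\e(z)\to0$, then $\e\log\|T(z)^{\pm1}\|=\max\big(|v^\e(z)|,\mp d(z)\big)+o(1)$.
\end{lemma}

\begin{proof}
Write $a\approx b$ if $\e\log(a/b)\to0$ at both points $(x,t)$ and $(y,0)$, uniformly in the coefficients that occur. By \eqref{pos}, $[h]^{1/2}$ is a norm on $\cS$, and $[h]^{1/2}\approx|h|$. By \eqref{star} and the triangle inequality,
\[
|h_w+c_1f|\approx|w|+|c_1||f|.
\]
For $\Psi\in e^{\ii\theta/\e}\cS$ we have $[\Psi]\le[\Psi]-[c_0\psi]\le|\Psi+c_0\psi|\,(|\Psi|+|c_0\psi|)$. Use this when $|c_0\psi|\le2|\Psi|$, and the triangle inequality otherwise. It follows that $|\Psi+c_0\psi|\approx|\Psi|+|c_0\psi|$. So the general solution satisfies
\[
\big|c_0\psi+e^{\ii\theta/\e}(h_w+c_1f)\big|\approx|c_0|\,e^{u^\e/\e}+|w|\,e^{-\im\theta/\e}+|c_1|\,|e^{\ii\theta/\e}f| .
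\]
From $(y,0)$ to $(x,t)$ the first two weights are multiplied by $e^{v^\e/\e}$ and $e^{-d/\e}$. The second has multiplicity $N-1$, and Liouville's formula gives $|\det T|=e^{-(N-1)d/\e}$. Hence the third weight is multiplied by a factor $\approx e^{-v^\e/\e}$. The lemma follows.
\end{proof}

\begin{lemma}\label{lemuniq}
At most one function is admissible at $(x,t)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $u$ be admissible. We show that
\begin{equation}\label{range}
u\le u_R\ \text{ on }\R\setminus\overline{\cI_r},\qquad u\ge u_{-R}\ \text{ on }\R\setminus\overline{\cI_l}.
\end{equation}
For $y>R$ we have $u_y=u_R+(y-R)\gamma_r$. On $\R\setminus\overline{\cI_r}$ we have $\gamma_r=0$ and $\partial_Y\gamma_r\ge1$. Let $\chi\ge0$ be a smooth cutoff whose support avoids $\overline{\cI_r}$, and put $\phi=\chi\,(u-u_R-\delta)_+$. Then (G2) gives
\[
\langle\partial_Y(u-u_R),\phi\rangle\ge(y-R)\int_\R\phi\qquad\text{for all }y>R.
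\]
So the trace of $\phi$ vanishes. This proves the first inequality, and the second is symmetric.

\emph{Step 2.} Let $\tilde u$ also be admissible. Put $v=u-\tilde u$, $\bar u=(u+\tilde u)/2$ and $Z=\{\lambda_l^\pm,\lambda_r^\pm\}$. Let $K\subset\R\setminus Z$ be compact. We claim that
\begin{equation}\label{claim}
\langle\partial_Yv,\phi\rangle\ge0\quad\text{if the trace of the test function }\phi\text{ vanishes outside }K\cap\{v>6\delta\}.
\end{equation}
The function $\gamma_j$ has a positive lower bound on $K\cap\cI_j$. Together with \eqref{range}, this gives $u_{-L}\le\bar u\le u_L$ on $K$ for some $L$. Choose $-L=y_1<\dots<y_n=L$ so that consecutive $u_{y_k}$ differ by less than $\delta$ on $K$. Put
\[
\chi_k=\big(2\delta-|\bar u-u_{y_k}|\big)_+,\qquad \phi_k=\frac{\phi\,\chi_k}{\max\big(\delta,\sum_i\chi_i\big)} .
\]
Since $\sum_i\chi_i\ge\delta$ on $K$, the test functions $\phi$ and $\sum_k\phi_k$ have the same trace. Where the trace of $\phi_k$ is positive, $u-u_{y_k}>\delta$ and $\tilde u-u_{y_k}<-\delta$. Applying (G2) to $u$ and to $\tilde u$ gives $\langle\partial_Yv,\phi_k\rangle\ge0$. Summation proves \eqref{claim}.

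\emph{Step 3.} For large real $z$ we have $u_{\pm R}=0$, so $v=0$ there by \eqref{range}. The odd extension of $v$ is harmonic outside a disc and grows at most linearly. Thus $v=bY+\mathcal O(1/|z|)$, and $b=0$ by (G1). So $(v-6\delta)_+$ has bounded support.

Take logarithmic cutoffs $0\le\chi^{(n)}\le1$ that vanish near $Z$, with $\chi^{(n)}\to1$ almost everywhere and $\|\nabla\chi^{(n)}\|_{L^2}\to0$. Apply \eqref{claim} to $\phi=\chi^{(n)}(v-6\delta)_+$ and let $n\to\infty$. This gives $\int|\nabla(v-6\delta)_+|^2\le0$, so $v\le6\delta$. Let $\delta\to0$ and exchange $u$ and $\tilde u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lemA2}(b), a subsequence of $u^\e(\cdot\,;x,t)$ converges locally uniformly to a harmonic function $u$. The growth conditions in (G1) follow from Lemma \ref{lemA2}(b),(c). By Lemma \ref{lemA2}(d), $v^\e\to v:=u-u_y$.

The functions $\e\log\|T\|$ are subharmonic in the whole plane, and locally uniformly bounded by Lemma \ref{lemA2}(a). By Lemma \ref{lemT} they converge almost everywhere to the function
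\[
W(z)=\max\big(|v(z)|,-d(z)\big),\qquad W(\bar z)=\max\big(|v(z)|,d(z)\big),\qquad z\in\C^+ .
\]
So $W$ is locally bounded and $\Delta W\ge0$. Caccioppoli's inequality gives $W\in H^1_\loc(\C)$. Since $|v(z)|=\min(W(z),W(\bar z))$, the function $v$ belongs to $H^1$ of every half-disc. This completes (G1).

Let the trace of a test function $\phi$ vanish outside $\{\pm v>\delta\}$. Since $d=0$ on $\R$, the test function
\[
\tilde\phi=\phi\,\min\big(1,(\pm v-|d|)_+/\delta\big)
\]
has the same trace. Where $\tilde\phi\neq0$, we have $W(z)=W(\bar z)=\pm v(z)$. Extend $\tilde\phi$ evenly to $\C$. Then
\[
\pm2\langle\partial_Yv,\phi\rangle=-\int_\C\nabla W\cdot\nabla\tilde\phi\ge0,
\]
which is (G2). By Lemma \ref{lemuniq}, the whole family $u^\e$ converges to the unique admissible function.

Lemma \ref{lemA2}(c) now shows that the limit over $Y$ in \eqref{mlim} exists and that $m^\e\to m$ pointwise. By Lemma \ref{lemA1}, the $m^\e$ are equicontinuous, and $\rho^\e$ and $J^\e$ are locally bounded in $L^2$ and $L^{4/3}$. The remaining assertions follow, since $\n$ does not occur in (G1) or (G2).
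\end{proof}

\subsection{The frozen polarization}

The flux of polarization relative to the fluid is $\mathsf K=\rho\,\mathsf J-J\,\mathsf S$. Splitting $\q_x$ into its parts parallel and orthogonal to $\q$ gives
\begin{equation}\label{K}
\|\mathsf K\|\le\rho\,\omega,\qquad \omega^2=\e^2\big(\rho|\q_x|^2-|\q_x\q^*|^2\big).
\end{equation}
By Lemma \ref{lemA1}(c), $\mathsf K$ is bounded in $L^{6/5}_\loc(\R\times[0,\infty))$. Fix $z\in\C^+$ with $U^\e(z)\to0$.

\begin{lemma}\label{lemcell}
For all $\Lambda,\delta>0$ there is $\delta'>0$ with the following property. Let $\e=1$ and $\|\q\|_{H^1(0,1)}\le\Lambda$. Suppose that \eqref{hx} has an $(N-1)$-dimensional space of solutions on which $[\,\cdot\,]$ is positive definite at each point, and that $\beta=\max|h_0|^2/[h]$, taken over this space, satisfies $\int_0^1\beta\le\delta'$. Then $\|\int_0^1\mathsf K\dif x\|\le\delta$.
\end{lemma}

\begin{proof}
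Suppose that the claim fails along a sequence $\delta'\to0$. Choose bases that are orthonormal for $[\,\cdot\,]$ at $x=0$. Each basis vector satisfies $[h]\le1$ and $\int|h_0|^2\le\delta'$. It is therefore bounded in $L^2$, and then in $C^1$ by \eqref{hx}. Along a subsequence the bases converge uniformly, and $\q$ converges uniformly and weakly in $H^1$.

In the limit $h_0=0$. By \eqref{hx} the vectors $\hat h$ are then constant and orthonormal, and $\q\hat h=0$. So the limit $\q$ is a scalar function times a constant vector, and its $\mathsf K$ vanishes. But $\mathsf K$ is real linear in $\q_x$, so $\int_0^1\mathsf K$ passes to the limit. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $t_*>0$ and put $M=(m_0(-\infty),m_0(+\infty))$. Average $m_t^\e=-J$ over $(-2L,-L)$, and use Lemma \ref{lemA1}(b) and monotonicity in $x$. This shows that $m(x,t)\to m_0(-\infty)$ as $x\to-\infty$, uniformly for $t\le t_*$. The same holds at $+\infty$. Hence $m$ takes values in $\overline M$. Moreover, for $\chi\in C_c^\infty(M)$ there is $L$ such that $\chi(m^\e)$ and $\chi'(m^\e)$ vanish for $|x|\ge L$, $t\le t_*$ and small $\e$.

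By \eqref{cons},
\begin{equation}\label{flux}
\frac{\dif}{\dif t}\int\chi(m^\e)\,\mathsf S\dif x=\int\chi'(m^\e)\,\mathsf K\dif x .
\end{equation}
At each time, cover $[-L,L]$ by cells of length $\e$. Call a cell good if, after rescaling to unit length, it satisfies the hypotheses of Lemma \ref{lemcell} with the solutions $h_w$. By Lemma \ref{lemA1}(a) and \eqref{beta}, the other cells have total length at most $C\Lambda^{-2}+o(1)$, uniformly in $t\le t_*$. On a good cell $\chi'(m^\e)$ varies by $\mathcal O(\e\Lambda^2)$. Use Lemma \ref{lemcell} on the good cells and the $L^{6/5}$ bound on the others. This gives
\[
\limsup_{\e\to0}\Big\|\int_0^{t_*}\!\!\int\chi'(m^\e)\,\mathsf K\dif x\dif t\Big\|\le C\delta+C\Lambda^{-1/3}.
\]
Since $\delta$ and $\Lambda$ are arbitrary, \eqref{flux}, (H3) and Theorem \ref{thm1} yield, at time $t_*$,
\begin{equation}\label{frozen}
\int\chi(m)\,\mathsf S^\e\dif x\longrightarrow\int\chi(m_0)\,\ba_0^*\ba_0\dif x=\int_M\chi(m)\,\mathsf P(m)\dif m .
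\end{equation}

By uniform approximation, \eqref{frozen} holds for all $\chi\in C_c(M)$. Let $0\le\chi\le1$ vanish near the jumps of $\n$. Apply \eqref{frozen} to the entries of $\chi\,(I-\mathsf P)$ and take the trace of the product with $\mathsf S^\e$. We obtain
\[
\int\chi(m)\,\big|\q^\e-\q^\e\mathsf P(m)\big|^2\dif x\longrightarrow0 .
\]
On a bounded interval $I$, the rest of the integral is at most $\int_I(1-\chi(m))\rho^\e\dif x$. This converges to $\int_{m(I)}(1-\chi)\dif m$, which is arbitrarily small for a suitable $\chi$.
\end{proof}

\subsection{The Riemann problem}

For step profiles, \eqref{uy} reduces to $u_y=y\gamma_l$ for $y\le0$ and $u_y=y\gamma_r$ for $y\ge0$.

\begin{lemma}\label{lemg}
For each $s$, the function \eqref{g} is well defined, and $\im g$ is admissible at $(\xi(s),1)$. The map $s\mapsto\xi$ is a decreasing homeomorphism of $\R$.
\end{lemma}

\begin{proof}
Let there be $n\le2$ bands. The normalization is a linear system for the monic polynomial $\prod(\zeta-\nu_\pm)$ of degree $n$. On each band the remaining factor of $\dif g$ is integrable and has constant argument. So any real polynomial with zero integrals has a zero inside each band. Hence the system has a unique solution, and $\nu_\pm\in(a_\pm,b_\pm)$. The normalization also removes the residue of $\dif g$ at infinity and makes $g$ real on $\R\setminus B$. This gives \eqref{ginf} and (G1).

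Put $u=\im g$. Each factor $(\zeta-\nu_\pm)/\cR$ is positive on the real line outside its own band. So on $\R\setminus B$ we have $u=0$, and $\partial_Yu=g'$ has the sign of $z-s$. On a band we have $\partial_Yu=0$, and the tangential derivative of $u$ has the sign of $(z-s)(\nu_\pm-z)$. Since $u$ vanishes at both ends of the band, it has the sign of $z-s$ there. This is the table of signs of \cite{WY}.

Fix a real $z\notin\{s,\lambda_{l}^\pm,\lambda_r^\pm\}$ and consider the curve $y\mapsto(u_y,\partial_Yu_y)$, along which both coordinates are nondecreasing. For $y\ge0$ it is the positive horizontal half-axis if $z\in\cI_r$, and the positive vertical half-axis otherwise. For $y\le0$ it is the negative horizontal half-axis if $z\in\cI_l$, and the negative vertical half-axis otherwise. The table says that $(u,\partial_Yu)$ lies on this curve: on the first part if $z>s$, and on the second if $z<s$. Hence $(u-u_y)\,\partial_Y(u-u_y)\ge0$ for all $y$, which gives (G2).

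Next let $s_k\to s$, and pass to a subsequence along which the $\nu_\pm$ converge. A band that shrinks to a point contributes to \eqref{g} a factor tending to $1$, and to $\xi$ a term tending to $0$. On a band that does not shrink, $\zeta-s_k$ times the factor of the other band is uniformly bounded, so the normalization passes to the limit. By uniqueness of the $\nu_\pm$, we get $\xi(s_k)\to\xi(s)$.

Thus $\xi(s)+2s$ is continuous and bounded, so $\xi$ is onto. If $\xi(s)=\xi(s')$, Lemma \ref{lemuniq} shows that the two functions $u$ coincide. Since $u+\partial_Yu$ has the sign of $z-s$ almost everywhere on $\R$, it follows that $s=s'$.
\end{proof}

\begin{lemma}\label{lemorth}
Let $\e=1$ and $A_l,A_r>0$. If $\q_0$ is continuous and equals the plane waves for $|x|\ge R$, then $\det\tau\not\equiv0$, whatever the polarizations are.
\end{lemma}

\begin{proof}
Put $\be_l=\q_0(-R)/A_l$ and $\be_r=\q_0(R)/A_r$. Let $T_0(z)$ be the entire propagator of \eqref{lax} from $(R,0)$ to $(-R,0)$. If $\tau w=0$ with $w\neq0$, then $h_w$ is a nonzero multiple of $f$. By \eqref{pw}, $f(R,0)$ is parallel to $(-k_r,\be_r^*)$, and the row $(-k_l,\be_l)$ annihilates $h_w(-R,0)$. So $\det\tau\equiv0$ would imply
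\[
(-k_l,\ \be_l)\,T_0(z)\begin{pmatrix}-k_r\\ \be_r^*\end{pmatrix}\equiv0 .
\]
There is a closed path along which both $\cR_l$ and $\cR_r$ change sign: encircle a common branch point if there is one, and otherwise one branch point of each. Continuation along this path replaces $k_j$ by $-1/k_j$. Hence
\[
(1,\ k_l\be_l)\,T_0(z)\begin{pmatrix}1\\ k_r\be_r^*\end{pmatrix}\equiv0 .
\]
Let $z\to+\infty$ along the real axis. Then $k_j\to0$ and $T_0$ stays bounded, so the first diagonal entry of $T_0$ tends to zero. But $T_0^*\sigma T_0=\sigma$ forces that entry to have modulus at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The functions $\q^\e(x,t)=\q(x/\e,t/\e)$ solve \eqref{eq} and satisfy (H1)--(H3) with step profiles. The limit $t\to\infty$ for $\q$ is the limit $\e\to0$ for $\q^\e$ at time $1$.

If $\n_l\n_r^*\neq0$, then \eqref{T} follows from Lemma \ref{lemU}. Otherwise, note that the rescaling does not change $\tau$. We carry out the smoothing of Appendix \ref{appA} on a fixed interval of the unscaled variable. The resulting matrices converge to the $\tau$ of Lemma \ref{lemorth}, so $U^\e\to0$ outside a discrete set. Thus \eqref{T} holds in both cases, and with it the conclusions of Theorems \ref{thm1} and \ref{thm2}. By Lemma \ref{lemg}, $u(\cdot\,;\xi,1)=\im g$ and $m(\xi,1)=\bar m(\xi)$. This proves (i).

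For (ii), let $\xi$ be uniformly distributed on $[-K,K]$. Consider the law of $(\xi,\q(\xi t+\cdot\,,t))$ on $[-K,K]\times C(\R;\C^N)$, with the topology of locally uniform convergence. By Lemma \ref{lemA1}(a) these laws are tight. Take any limit law as $t\to\infty$. It is invariant under translations of the potential, because a translation by $y$ changes $\xi$ by $y/t$. By Theorem \ref{thm2}, the potential is almost surely of the form $q\,\n_\xi$, with $\E|q(0)|^4<\infty$.

The value $\rr(0)$ depends continuously on the potential (Appendix \ref{appB}), and $|\q\rr|\le|\q|$ is uniformly integrable. Condition on $\xi\in(\xi_1,\xi_2)$ and integrate the first equation of \eqref{du}. This shows that the Lyapunov exponent \eqref{lyap} of the stationary potential $q$ is
\[
\gamma(z)=\frac{\im g(z;\xi_2)-\im g(z;\xi_1)}{\xi_2-\xi_1}.
\]

Let $I$ be a compact interval. If $I$ avoids $B(\xi_1)$ and $B(\xi_2)$, then $\gamma$ extends harmonically across $I$ and vanishes on $I$. So $\gamma/Y-\partial_Y\gamma\to0$ uniformly on $I$ as $Y\to0$. If $I$ lies in the interior of both sets, then $\partial_Y\gamma\to0$ uniformly on $I$. By Lemma \ref{lemB}, almost surely $q$ is reflectionless on $I$ in the first case, and has no spectrum inside $I$ in the second.

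Apply this to all rational $\xi_1,\xi_2$ and all $I$ with rational ends. Since $s(\xi)$ is continuous, the characterization in Section \ref{secg} gives $q\in\cW(\xi)$ almost surely. The distance in (ii), truncated at $1$, is a bounded function of $\xi$ and the potential. It is continuous except at finitely many $\xi$, and it vanishes almost surely under every limit law. Its expectation therefore tends to zero, which proves (ii).
\end{proof}

\section{Conclusions}

The $g$-function mechanism of the scalar Riemann problem extends to the defocusing Manakov system, because the transverse solutions of the Lax pair neither grow nor decay at an exponential rate in $1/\e$. This gives the semiclassical limit at all times for single-phase data without orthogonal jumps. The density and momentum follow the scalar equation, and the polarization stays attached to the mass coordinate. For step-like data one finds the six scalar patterns with one contact discontinuity. The phase shifts, the inner structure of the contact layer, and data with overlapping counterflows remain to be studied.

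\appendix

\section{The Cauchy problem and the a priori estimates}\label{appA}

Let $\q_l$ and $\q_r$ be the plane wave solutions that agree at $t=0$ with $\ba_0e^{\ii S_0/\e}$ for $x\le-R$ and $x\ge R$ respectively. Let $\chi$ increase smoothly from $0$ to $1$ on $[-1,1]$. The function $\q_b=(1-\chi)\q_l+\chi\q_r$ solves \eqref{eq} up to a smooth error with compact support in $x$.

For fixed $\e$ and any integer $k\ge1$, the usual contraction argument gives a unique local solution with $\q-\q_b\in C_tH^k$. It depends continuously on the datum and persists while $\|\q\|_{L^\infty}$ stays bounded. Part (a) of the next lemma provides that bound, so the solution is global. By continuous dependence in $H^1$, we may replace each datum by a smooth one that equals $\q_b$ for large $|x|$. The replacement can be so close that neither (H3) nor the conclusions of the theorems are affected.

\begin{lemma}\label{lemA1}
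Assume {\rm(H1)--(H3)}. On bounded time intervals the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\int_I(\e^2|\q_x|^2+\rho^2)\dif x\le C$, uniformly over all unit intervals $I$. The functions $m^\e$ are locally bounded and equicontinuous.
\item $\int_{-2L}^{-L}|J+2\mu_lA_l^2|\dif x+\int_L^{2L}|J+2\mu_rA_r^2|\dif x\le CL^{1/2}$ for $L\ge1$.
\item $\omega^2+\rho^3$ is bounded in $L^1_\loc(\dif x\dif t)$, where $\omega$ is defined in \eqref{K}.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e_j=\frac12|\e\q_x+2\ii\mu_j\q|^2+\frac12(\rho-A_j^2)^2$. This is the energy density plus a linear combination of $J$, $\rho$ and $1$. So it obeys a conservation law, with a flux $F_j$ that we normalize to vanish on $\q_j$. The energy flux cancels in $F_r-F_l$, which is therefore a linear combination of $F$, $J$ and $1$. Put $\mathcal E=\int\big((1-\chi)e_l+\chi e_r\big)\dif x$. Integrating the term $\rho_{xx}$ by parts, we get
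\[
\mathcal E'=\int\chi'\,(F_r-F_l)\dif x\le C(1+\mathcal E).
\]
By (H3), $\mathcal E(0)\le C$, so $\mathcal E(t)\le C$. This gives the integral bound in (a), and (b) follows by the Cauchy--Schwarz inequality. Averaging $m_t^\e=-J$ over an interval of length $\delta\le1$ gives $|m^\e(x,t)-m^\e(x',t')|\le C(\delta^{1/2}+|t-t'|/\delta)$ for $|x-x'|\le\delta$. This completes (a).

For $0\le\varphi\in C_c^\infty(\R)$, the laws \eqref{cons} give
\[
\frac{\dif}{\dif t}\int\varphi\,m^\e J=\int\varphi\,(\rho F-J^2)+\int\varphi'm^\e F,\qquad \rho F-J^2=\omega^2+\frac{\rho^3}{2}+\frac{\e^2}{2}\rho_x^2-\frac{\e^2}{8}(\rho^2)_{xx}.
\]
Moreover $\int\varphi'm^\e\rho_{xx}=\int(\varphi'''m^\e\rho+\frac32\varphi''\rho^2)$. After integration in time, every term other than the three nonnegative ones is bounded by (a). This proves (c).
\end{proof}

\begin{lemma}\label{lemA2}
Assume {\rm(H1)--(H3)}. Then:
\begin{enumerate}[label={\rm(\alph*)}]
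\item $\big|\e\log\|T(z)\|\big|\le C(1+|z|^2)$ on $\C$;
\item $|u^\e-\im\theta|\le C(1+|z|)$ on $\C^+$;
\item $\big|2Y(u^\e(\ii Y;x,t)-xY)-m^\e(x,t)\big|\le C(Y^{-1}+\e)$ for $Y\ge1$;
\item $u^\e(\cdot\,;y,0)\to u_y$ locally uniformly in $\C^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{lax} and \eqref{ue},
\begin{gather}
\partial_x(u^\e-\im\theta)=\re(\q\rr),\qquad \partial_t(u^\e-\im\theta)=\re\Big(z\q\rr+\frac{\ii\e}{2}\q_x\rr\Big),\label{du}\\
\e\rr_x=2\ii z\rr+\q^*-(\q\rr)\rr.\label{ric}
\end{gather}
Join a point of the line $t=0$ to $(x,t)$ by two horizontal segments and a vertical segment at $x_*$. Average over $x_*$ against a fixed smooth probability density of compact support. Then (a) follows from Gronwall's inequality for $T^{\pm1}$ and Lemma \ref{lemA1}(a), and (b) follows from \eqref{du} and $|\rr|<1$.

For (c), let $z=\ii Y$, and let $\|\cdot\|_p$ denote the supremum of the $L^p$ norms over unit intervals. Equation \eqref{ric} gives $\e\partial_x|\rr|\le-2Y|\rr|+|\q|$, so $\|\rr\|_4\le C/Y$. It also gives
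\[
\rr(x)=\int_0^\infty e^{-2Ys}\big(\q^*-(\q\rr)\rr\big)(x-\e s)\dif s .
\]
Since $\|\q(\cdot-\e s)-\q\|_2\le Cs$, it follows that $\|2Y\rr-\q^*\|_2\le C/Y$. By \eqref{du} and \eqref{ric}, with errors measured in $\|\cdot\|_1$,
\begin{align*}
2Y\partial_x(u^\e-xY)&=\rho+\mathcal O(Y^{-1}),\\
2Y\partial_tu^\e&=-Y\im\big(2\e\q_x\rr-(\q\rr)^2-\e(\q\rr)_x\big)=-J+\mathcal O(Y^{-1})+\e\,\partial_x\mathcal O(1).
\end{align*}
Integration along the averaged paths proves (c).

For (d), let $t=0$ and $Y>\|A_0\|_{L^\infty}$. The vector $\tilde\rr=e^{\ii S_0/\e}\rr$ solves \eqref{ric} with $z$ and $\q$ replaced by $z-\mu_0$ and $\ba^\e$. With $\ba_0$ in place of $\ba^\e$, the right-hand side vanishes at
\[
\bk=\frac{\ii\ba_0^*}{z-\mu_0+\cR},\qquad \cR=\cR(z;\mu_0-A_0,\mu_0+A_0),\qquad |\bk|<1.
\]
If $\bk_\delta$ is a mollification of $\bk$, then
\[
\e\partial_x|\tilde\rr-\bk_\delta|\le-2\big(Y-\|A_0\|_{L^\infty}\big)|\tilde\rr-\bk_\delta|+2|\ba^\e-\ba_0|+C_z|\bk-\bk_\delta|+\e|\bk_\delta'| .
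\]
Integrate over a bounded interval, let $\e\to0$, and then let $\delta\to0$. This gives $\tilde\rr\to\bk$ in $L^1_\loc$. Hence $\re(\q\rr)\to\re(\ba_0\bk)=\im\cR-Y$ in $L^1_\loc$. This proves (d) for large $Y$. By (b) and harmonicity it holds in all of $\C^+$.
\end{proof}

\section{Stationary potentials and the reflectionless property}\label{appB}

Let $\e=1$ and $z\in\C^+$. For any continuous potential, \eqref{ric} has exactly one solution with $|\rr|\le1$ on $(-\infty,0]$. It exists because the closed unit ball is forward invariant. By \eqref{mono}, any such solution comes from a solution $\psi$ of the $x$-equation that is square integrable at $-\infty$. All nonzero solutions of that kind have $[\psi]<0$, so they form a line. This gives uniqueness. By the Arzel\`a--Ascoli theorem, $\rr(0)$ is then continuous under locally uniform convergence of the potential.

For a scalar potential $q$ denote this solution by $r_-$. For the vector potential $q\,\n$ we then have $\rr=r_-\n^*$. Let $r_+=\Psi_0/\hat\Psi$ for the solution $\Psi$ that is square integrable at $+\infty$. Both $r_\pm$ are analytic in $\C^+$, with modulus less than $1$. The potential is \emph{reflectionless} on a set if $r_-=\bar r_+$ almost everywhere on it. Put $G=(1+r_+r_-)/(1-r_+r_-)$. Then $\ii G$ is the trace of the Weyl matrix, so the measure of this Herglotz function is supported exactly on the spectrum.

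Let $q$ be a stationary random continuous potential with $\E|q(0)|<\infty$. Its Lyapunov exponent is
\begin{equation}\label{lyap}
\gamma(z)=Y+\E\re(qr_-).
\end{equation}
The next lemma is Kotani's argument \cite{Kot,DJ}, combined with the formula of Johnson and Moser \cite{JM}. We include the proof because $q$ is not known to be bounded or ergodic.

\begin{lemma}\label{lemB}
Let $I$ be a compact interval, and let $Y\to0$. If $\gamma/Y-\partial_Y\gamma\to0$ uniformly on $I$, then $q$ is almost surely reflectionless on $I$. If $\partial_Y\gamma\to0$ uniformly on $I$, then almost surely there is no spectrum in the interior of $I$.
\end{lemma}

\begin{proof}
The equations $r_-'=2\ii zr_-+\bar q-qr_-^2$ and $r_+'=-2\ii zr_++q-\bar qr_+^2$ give
\begin{align*}
\tfrac12\big(\log(1-|r_-|^2)\big)'&=\frac{2Y|r_-|^2}{1-|r_-|^2}-\re(qr_-),&
\big(\log(1-r_+r_-)\big)'&=-qr_--\bar qr_+,\\
\tfrac12\big(\log(1-|r_+|^2)\big)'&=-\frac{2Y|r_+|^2}{1-|r_+|^2}-\re(\bar qr_+),&
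\Big(\frac{r_+\,\partial_zr_-}{1-r_+r_-}\Big)'&=q\,\partial_zr_-+\ii(G-1).
\end{align*}
By the ergodic theorem, the derivative of a real stationary process has mean zero as soon as its positive or its negative part is integrable. The three logarithmic identities therefore give
\[
\frac\gamma Y=\E\,\frac{1+|r_-|^2}{1-|r_-|^2}=\E\,\frac{1+|r_+|^2}{1-|r_+|^2}.
\]
In particular $G$ is integrable. Since $|\partial_zr_-|\le1/Y$, the fourth identity gives $\partial_Y\gamma=\E\re G$. Averaging the two expressions for $\gamma/Y$, we find
\[
\frac\gamma Y-\partial_Y\gamma=\E\,\frac{(1-|r_+r_-|^2)\,|r_--\bar r_+|^2}{(1-|r_+|^2)(1-|r_-|^2)\,|1-r_+r_-|^2}\ge\frac14\,\E|r_--\bar r_+|^2 .
\]
Integrate over $I$ and apply Fatou's lemma. The last inequality proves the first assertion, and $\partial_Y\gamma=\E\re G$ proves the second.
\end{proof}

\end{document}
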